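\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,theorem}
\theorembodyfont{\rmfamily}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{formula}[thm]{Formula}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\qed}{\hfill{\bf q.e.d}\medskip}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\E}{\mathcal{E}}

\title{The volume of the Einstein tensor \\ and metric uniformization
in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Leibon \cite{Le} uniformizes a surface by maximizing a function on itsnegatively curved metrics, a function he builds out of hyperbolic
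volume. He closes by asking whether geometric structures on
3-manifolds can be found in a similar way. The goal of this paper is to
prove the inequality on which such a method must rest: in dimension
three there is an objective function on negatively curved metrics
whose critical points produce the hyperbolic structure, and whose
global maximum is the hyperbolic volume.

Let $g$ be a metric on a closed 3-manifold $N$, with scalar curvature
$R_g$ and Einstein tensor $P=\Ric-\frac12R_g\,g$. The eigenvalues
$k_1,k_2,k_3$ of $P$ are the negatives of the principal sectional
curvatures. When they are nonnegative we set
\[ V(g)=\int_N\sqrt{\det P}\;dv_g=\int_N\sqrt{k_1k_2k_3}\;dv_g . \]
This is the volume of the Einstein tensor, introduced by Chow and
Hamilton \cite{CH}. We prove that any map $f$ to $N$ from any closed
Riemannian 3-manifold $(M,h)$ satisfies
\[ |\deg f|\;V(g)\ \le\ \int_M\left(R_h^-/6\right)^{3/2}dv_h ,
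\qquad R_h^-=\max(-R_h,0). \]
In particular, if $N$ carries a hyperbolic metric $g_0$, then every
nonpositively curved $g$ traps the hyperbolic volume between the
geometric and arithmetic means of its curvatures:
\begin{equation}\label{squeeze}
\int_N (k_1k_2k_3)^{1/2}\,dv_g\ \le\ \Vol(g_0)\ \le\
\int_N\left(\frac{k_1+k_2+k_3}{3}\right)^{3/2}dv_g .
\end{equation}
The left inequality is, to our knowledge, new. It would follow from
Chow and Hamilton's conjecture that the cross curvature flow converges.
The right inequality, which we obtain for arbitrary metrics, is
Schoen's conjecture in dimension three, and the only earlier proof we
know of uses Perelman's Ricci flow with surgery. The proof here uses no
flow. In brief, we deform $f$ so as to minimize the integral of the sum
of the singular values of its differential. The orthogonal part of the
differential is then a divergence free frame, and the Bochner formula
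for this frame sees nothing of $h$ but its scalar curvature.

We do not show that $V$ attains its maximum without already knowing
that $N$ is hyperbolic, so this is not a new proof of hyperbolization.

In section \ref{sec:2} we give the computation in the ideal case of a
smooth minimizer. In section \ref{sec:3} we construct approximate
energies whose minimizers are regular enough to use. In section
\ref{sec:4} we prove the inequality, and in section \ref{sec:5} we
apply it to uniformization and find the cases of equality. Section
\ref{sec:6} lists some questions. Earlier work is discussed in the
remarks which close the sections.

\section{The Polar Frame and Scalar Curvature}\label{sec:2}

Throughout, $(M,h)$ and $(N,g)$ are smooth, closed, connected, oriented
Riemannian 3-manifolds, and $g$ has nonpositive sectional curvature.
Let $\psi:M\to N$ be a map, smooth for now, and let $u=d\psi$. For a
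section $\sigma$ of $T^*M\otimes\psi^*TN$ and an orthonormal basis
$e_i$ we write $\sigma_i=\sigma(e_i)$,
$\nabla_j\sigma_i=(\nabla_{e_j}\sigma)(e_i)$ and
$\dv\sigma=\sum_i\nabla_i\sigma_i$.

At a given point choose orthonormal bases $e_i$ of $TM$ and $\nu_i$ of
$TN$ with
\[ u_i=s_i\nu_i,\qquad s_1\ge s_2\ge s_3\ge0 . \]
We call $\sigma$ {\it diagonal with entries $b_i$} if
$\sigma_i=b_i\nu_i$. Set
\[ T=s_1+s_2+s_3,\qquad D=(s_1s_2s_3)^{1/3}=|\det u|^{1/3}. \]
So $T$ is the trace norm of $u$. Where $u$ is invertible, define
\[ U=u(u^*u)^{-1/2},\qquad Z=D\,(u^*)^{-1}. \]
These are smooth functions of $u$, homogeneous of degree zero, and they
are diagonal with entries $1$ and $D/s_i$ respectively. We call $U$ the
{\it polar frame}.

Let $p_{ij}\ge0$ be minus the sectional curvature of the plane of
$\nu_i$ and $\nu_j$. The three numbers $p_{23},p_{31},p_{12}$ are the
diagonal entries of $P$, so their product is at least $\det P$ by
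Hadamard's inequality. Hence
\begin{equation}\label{amgm}
W:=\sum_{i\ne j}p_{ij}s_is_j\ \ge\ 6(\det P)^{1/3}D^2 .
\end{equation}

For the second derivatives of $\psi$ we use the notation
\[ H_{jik}=\ip{\nabla_ju_i}{\nu_k}=H_{ijk},\qquad
A_{jik}=\ip{\nabla_jU_i}{\nu_k}=-A_{jki}, \]
\[ y_{jk}=\frac{H_{jkk}}{s_k},\qquad
\bar y_j=\frac13\sum_ky_{jk},\qquad
\Delta_j^2=\sum_k(y_{jk}-\bar y_j)^2 . \]
Differentiating the polar decomposition, the determinant and the
inverse of a matrix gives the following.

\begin{formula}\label{der}
Where $u$ is invertible,
\[ A_{jik}=\frac{H_{jik}-H_{jki}}{s_i+s_k},\qquad
\nabla_jT=\sum_ks_ky_{jk},\qquad \nabla_jD=D\bar y_j, \]
\[ \ip{\nabla_jZ_i}{\nu_k}
=D\left(\frac{\delta_{ik}\bar y_j}{s_i}-\frac{H_{jki}}{s_is_k}\right),
\qquad \ip{\dv Z}{\nu_k}=-\frac{2\nabla_kD}{s_k}. \]
\end{formula}
The last identity follows from the one before it, since
$H_{jkj}=H_{kjj}$.

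The whole argument rests on the next sign.

\begin{lemma}[The Polar Frame Lemma]\label{polar}
Where $u$ is invertible,
\[ Q:=\sum_{i,j}\ip{\nabla_jU_i}{\nabla_iU_j}\ge0 . \]
\end{lemma}
\pf We have $Q=\sum_{i,j,k}A_{jik}A_{ijk}$. The terms with $i=j$ are
squares, and those with $i\ne j$ and $k\in\{i,j\}$ vanish. With
$x_1=A_{123}$, $x_2=A_{231}$, $x_3=A_{312}$, the remaining terms add up
to $-2(x_1x_2+x_2x_3+x_3x_1)$. In terms of $q_1=x_2+x_3$,
$q_2=x_3+x_1$, $q_3=x_1+x_2$ this is
\[ \sum_iq_i^2-\frac12\Big(\sum_iq_i\Big)^2 . \]
By formula \ref{der} and the symmetry of $H$ in its first two indices,
\[ \sum_is_iq_i=(H_{123}-H_{132})+(H_{231}-H_{213})+(H_{312}-H_{321})=0. \]
So the $q_i$ are neither all positive nor all negative. Therefore
$|\sum q_i|$ is at most the sum of two of the $|q_i|$, and
$(\sum q_i)^2\le2\sum q_i^2$. \qed

Now let $\sigma$ and $\beta$ be any two smooth sections, and let $Y$ be
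the vector field $Y_i=\sum_j\ip{\nabla_j\sigma_i}{\beta_j}$. Commuting
derivatives gives
\begin{equation}\label{pointwise}
\dv Y=\sum_{i,j}\ip{\nabla_j\sigma_i}{\nabla_i\beta_j}
+\sum_j\ip{\nabla_j\dv\sigma}{\beta_j}+\mathcal K(\sigma,\beta),
\end{equation}
where
\[ \mathcal K(\sigma,\beta)=\sum_{i,j}\Ric^h_{ij}\ip{\sigma_i}{\beta_j}
+\sum_{i,j}\ip{R^N(u_i,u_j)\sigma_i}{\beta_j}. \]
If $\sigma$ and $\beta$ are diagonal with entries $b_i$ and $c_i$, then
\begin{equation}\label{K}
\mathcal K(\sigma,\beta)=\sum_i\Ric^h_{ii}\,b_ic_i
+\sum_{i\ne j}p_{ij}s_is_j\,b_ic_j .
\end{equation}
Integrating \eqref{pointwise} we get:

\begin{formula}[The Bochner Formula]\label{boch}
\[ \int_M\sum_{i,j}\ip{\nabla_j\sigma_i}{\nabla_i\beta_j}
-\ip{\dv\sigma}{\dv\beta}+\mathcal K(\sigma,\beta)=0 . \]
\end{formula}

Here is the ideal case. Suppose $\psi$ is a smooth minimizer of
$\int_MT$. Where $u$ is invertible the Euler--Lagrange equation is
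$\dv U=0$. For $\sigma=\beta=U$ we then have
$Y_i=-\ip{U_i}{\dv U}=0$, and \eqref{pointwise} becomes
\[ Q+R_h+W=0 . \]
By lemma \ref{polar} and \eqref{amgm},
$\sqrt{\det P}\,|\det u|\le(R_h^-/6)^{3/2}$ at every point. Integrating
gives the inequality we want.

However, the trace norm has linear growth and is neither smooth nor
strictly convex, so we cannot count on a minimizer being even
continuous. The next two sections get around this.

\begin{remark}
With $\sigma=\beta=u$, formula \ref{boch} is that of Eells and Sampson
\cite{ES}. On surfaces, the energy $\int T$ of a diffeomorphism was
studied by Trapani and Valli \cite{TV}; between hyperbolic surfaces its
critical points are the minimal Lagrangian maps (see \cite{BMS}).
Energies built from singular values also appear in \cite{DU}. Special
orthonormal frames were used to study scalar curvature by Nester
\cite{Ne}, and harmonic maps to the circle by Stern \cite{St}.
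\end{remark}

\section{Approximating the Trace Norm}\label{sec:3}

The approximation must be chosen with some care. What we will need is
that its leading correction to $T$ be a negative multiple of $D$.

\subsection*{Parameters}
Fix a smooth map $f:M\to N$ and a smooth function $\alpha$ on $N$ with
\[ 0\le\alpha\le(\det P)^{1/6},\qquad
\operatorname{supp}\alpha\subset\{\det P>0\}. \]
There are two small parameters. First we choose $\mu\in(0,1/100)$, and
then $\kappa>0$, which is always assumed to be below a threshold
depending on $\mu$. Constants written $C$ depend only on
$h,g,f,\alpha$. Constants written $c_\mu$, and those implied by
$O(\cdot)$, may also depend on $\mu$. None of them depends on $\kappa$.

By {\it the cone} we mean the set of matrices with $D>\mu T$. On the
cone $s_3\ge\mu^3s_1$, since $D^3\le s_1^2s_3$. So the closure of the
cone meets the unit sphere in a compact set of invertible matrices.

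\subsection*{The norm}
The trace norm is dual to the operator norm. We shrink the operator
norm's unit ball and define
\[ \|u\|_\kappa=\max\left\{\ip{\tau}{u}\ :\ \tau^*\tau<I,\
\det(I-\tau^*\tau)\ge\kappa^3\right\}. \]

\begin{lemma}\label{norm}
The function $\|\cdot\|_\kappa$ is a norm, invariant under orthogonal
changes of both bases and smooth away from $0$, and
$T/2\le\|u\|_\kappa\le T$. Its gradient $\tau(u)$ is diagonal with
entries $1>t_1\ge t_2\ge t_3\ge0$, and
\begin{equation}\label{aniso}
D^3\le\left(2s_3/s_1+3\kappa\right)t_2s_1^2s_2 .
\end{equation}
On the cone,
\begin{equation}\label{expand}
\tau=U-\frac\kappa2Z+O(\kappa^2),
\end{equation}
and the derivative of the remainder with respect to $u$ is
$O(\kappa^2/|u|)$.
\end{lemma}
\pf At a diagonal $\tau$ with entries $t_i\in[0,1)$, the Hessian of
$-\frac12\log\det(I-\tau^*\tau)$ in the direction $X$ is
\[ \sum_{i,k}\frac{X_{ik}^2+t_it_kX_{ik}X_{ki}}{(1-t_i^2)(1-t_k^2)}, \]
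which is positive definite. So we are maximizing over a symmetric
convex body with smooth, positively curved boundary. Its support
function is smooth away from $0$, and the gradient is the maximizer.
The body contains $\frac12$ times every orthogonal matrix, which gives
the comparison with $T$.

The maximizer is the unique boundary point with
$u=\rho\,\tau(I-\tau^*\tau)^{-1}$ for some $\rho>0$. That is,
\[ s_i=\frac{\rho\,t_i}{1-t_i^2},\qquad\prod_i(1-t_i^2)=\kappa^3 . \]
In particular $1-t_1^2\le\kappa$, so $\rho\le2\kappa s_1$. Thus either
$t_2\ge\frac12$, or else
$t_2\ge\frac34s_2/\rho\ge s_2/(3\kappa s_1)$. Each alternative implies
\eqref{aniso}.

For invertible $u$, with $S=(u^*u)^{1/2}$, the equations say that
$\tau=Ut$, where
\[ t=\left(I+\tfrac14\rho^2S^{-2}\right)^{1/2}-\tfrac12\rho S^{-1},
\qquad\rho\,(\det t)^{1/3}=\kappa D . \]
By the implicit function theorem, on a compact set of invertible
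matrices $\rho$ is a smooth function of $(u,\kappa)$ up to $\kappa=0$,
and $\rho=\kappa D+O(\kappa^2)$. Taylor's theorem in $\kappa$ and
homogeneity in $u$ now give \eqref{expand} and the bound on the
derivative. \qed

\subsection*{The energy}
Let $w:[0,\infty)\to[0,\infty)$ be smooth and nondecreasing, zero near
$0$, with
\[ w(r)=(2r/\mu)^{\kappa^2}\quad\mbox{for }r\ge\mu/2, \]
and let $\Gamma(r)=\int_0^rw$. From now on $w$ abbreviates
$w(\|u\|_\kappa)$. Then $w\ge1$ when $T\ge\mu$, and we can choose $L$
so that $w\ge1/\mu$ when $T\ge L$. Next choose $L'$ and a smooth cutoff
$\zeta:[0,\infty)\to[0,1]$ with
\[ \zeta=1\mbox{ on }[0,L],\qquad\zeta=0\mbox{ on }[L',\infty),
\qquad|r\zeta'(r)|\le\kappa . \]
Finally put $\eta=\kappa^2(1+L')^{-3}$ and
\[ F(u)=\Gamma(\|u\|_\kappa)+\eta\,(1+|u|^2)^2 . \]
This integrand is smooth. For fixed parameters it is comparable to
$\langle u\rangle^4$ and its Hessian is comparable to
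$\langle u\rangle^2I$, where $\langle u\rangle=(1+|u|^2)^{1/2}$.

In dimension three $W^{1,4}$ embeds compactly in $C^0$. So the direct
method gives a map $\psi\in W^{1,4}(M,N)$ minimizing $\int_MF(d\psi)$
in the homotopy class of $f$. We work with this $\psi$ until the end of
section \ref{sec:4}. It is a weak solution of
\begin{equation}\label{EL}
\dv\sigma=0,\qquad\sigma=F'(u)=w\tau+4\eta(1+|u|^2)u .
\end{equation}
Note that $\sigma$ is diagonal with entries $b_i\ge wt_i$.

We quote one classical regularity theorem \cite[Theorem 1.11.1$'$]{Mo},
which is used in the same way in \cite{SU}. Let $G(x,y,p)$ be a smooth
integrand such that $G$ and its derivatives in $x,y$ up to order two
are bounded by a multiple of $\langle p\rangle^4$, such that
$G_p,G_{px},G_{py}$ are bounded by a multiple of $\langle p\rangle^3$,
and such that $G_{pp}$ is comparable to $\langle p\rangle^2I$. Then a
continuous $W^{1,4}$ weak solution $z$ of the Euler--Lagrange system is
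locally in $W^{2,2}$, and $\langle\partial z\rangle\,|\partial^2z|$ is
locally in $L^2$.

This applies to $\psi$ in local coordinates. It gives
$\langle u\rangle^2\in W^{1,2}\subset L^6$, and so
\begin{equation}\label{reg}
u\in L^{12},\qquad\langle u\rangle\,|\nabla u|\in L^2 .
\end{equation}
In particular \eqref{EL}, formula \ref{der} and lemma \ref{polar} hold
almost everywhere.

\begin{lemma}\label{weak}
If $\beta$ is a $W^{1,2}$ section with $|\beta|/\langle u\rangle$ and
$|\nabla\beta|/(1+|\nabla u|)$ bounded, then
\[ \int_M\sum_{i,j}\ip{\nabla_j\sigma_i}{\nabla_i\beta_j}
+\mathcal K(\sigma,\beta)=0 . \]
\end{lemma}
\pf Formula \ref{boch} extends to maps in $W^{1,12}$ and sections in
$W^{1,2}$. To see this, embed $N$ in a Euclidean space, approximate the
map by smooth maps to $N$, and project smooth approximations of the
sections to the tangent spaces; every term converges.

Apply the formula to $\beta$ and $\sigma^{(m)}=\chi(|u|/m)\sigma$,
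where $\chi$ is smooth, compactly supported and equal to $1$ near $0$.
Uniformly in $m$, $|\sigma^{(m)}|$ is bounded by a multiple of
$\langle u\rangle^3$ and $|\nabla\sigma^{(m)}|$ by a multiple of
$\langle u\rangle^2|\nabla u|$. By \eqref{reg} and dominated
convergence we may let $m\to\infty$, and then use \eqref{EL}. \qed

Our first estimate comes from the choice $\beta=u$. Put
\[ \E=\sum_{i,j}\ip{\nabla_j\sigma_i}{\nabla_iu_j}
=\sum_jF''(u)(\nabla_ju,\nabla_ju)\ge0,
\qquad M_\alpha=\psi^{-1}(\operatorname{supp}\alpha). \]

\begin{lemma}[The Coarse Estimate]\label{coarse}
\[ \int_M|u|\ +\ \int_M\E\ +\ \int_{M_\alpha}w\,t_2s_1^2s_2\ \le\ C . \]
\end{lemma}
\pf For small $\kappa$ we have $\Gamma(r)\le4(1+r^2)$ and $\eta\le1$,
so $\int F(u)\le\int F(df)\le C$. Also $rw(r)\le2\Gamma(r)+1$, which
gives $\ip{\sigma}{u}\le4F(u)+1$. Hence $\int\ip{\sigma}{u}\le C$. This
bounds the first integral, as $|u|\le2\ip{\sigma}{u}+1$.

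By lemma \ref{weak} with $\beta=u$, and \eqref{K},
\[ \int_M\E+\sum_{i\ne j}p_{ij}\,b_is_is_j^2
=-\int_M\sum_i\Ric^h_{ii}\,b_is_i\le C\int_M\ip{\sigma}{u}\le C . \]
Every term on the left is nonnegative. On $M_\alpha$ the $p_{ij}$ have
a positive lower bound, and we keep the term $i=2$, $j=1$. \qed

We also need to know how much of the second derivative $\E$ controls.
Let
\[ G_j=\Delta_j^2+\sum_{k\ne j}\frac{s_k}{s_j}\,y_{jk}^2 . \]

\begin{lemma}\label{ell}
Almost everywhere that $u$ lies in the cone,
\[ \E\ge\frac{\kappa wD}{4}\sum_jG_j\qquad\mbox{and}\qquad
\E\ge c_\mu w\left(|u||A|^2+\kappa\frac{|H|^2}{|u|}\right). \]
\end{lemma}
\pf Since $\Gamma$ and the quartic term are convex,
$\E\ge w\sum_j\ip{\nabla_j\tau}{\nabla_ju}$. By \eqref{expand} and
formula \ref{der}, the sum here equals
\[ \sum_j\sum_{i<k}(s_i+s_k)A_{jik}^2
+\frac{\kappa D}{2}\sum_j\Big(\Delta_j^2
+\sum_{i\ne k}\frac{H_{jik}H_{jki}}{s_is_k}\Big)
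+O\Big(\kappa^2\frac{|H|^2}{|u|}\Big). \]
Now $2H_{jik}H_{jki}=H_{jik}^2+H_{jki}^2-(s_i+s_k)^2A_{jik}^2$. So the
middle term is $\frac12\kappa D\,\mathcal G+O(\kappa|u||A|^2)$, where
\[ \mathcal G=\sum_j\Delta_j^2
+\sum_j\sum_{i\ne k}\frac{H_{jik}^2}{s_is_k}. \]
For $k\ne j$ we have $H_{jkk}=H_{kjk}$, so the double sum contains the
term $H_{jkk}^2/(s_js_k)=(s_k/s_j)y_{jk}^2$. Thus
$\mathcal G\ge\sum_jG_j$. It also follows that the double sum controls
every component of $H$ except the $H_{jjj}$, and these are then
controlled by the $\Delta_j$. So $D\mathcal G\ge c_\mu|H|^2/|u|$. For
small $\kappa$ the two error terms are therefore absorbed by half of
the two main terms, and both claims follow. \qed

\begin{remark}
The function $-\log\det(I-\tau^*\tau)$ is the standard barrier for the
operator norm ball in convex optimization \cite{NN}.
\end{remark}

\section{The Comparison Theorem}\label{sec:4}

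We now put the polar frame into the Bochner formula, with a weight
which is nearly $\alpha D$. Let
\[ \varphi=\zeta(T)\,(D-\mu T-\mu)_+,\qquad
\Phi=\alpha(\psi)\,\varphi . \]
Below we write $\alpha$ for $\alpha(\psi)$.

\begin{lemma}[The Sharp Estimate]\label{sharp}
\[ \int_Mw\,\Phi\,(R_h+W)\ \le\ C\mu^{1/4}+O(\sqrt\kappa). \]
\end{lemma}
\pf The product $\varphi U$ is a compactly supported Lipschitz function
of $u$, so lemma \ref{weak} applies to $\beta=\Phi U$. Both $\beta$ and
$\nabla\beta$ vanish almost everywhere outside
$\Sigma=M_\alpha\cap\{\varphi>0\}$, so we work at a point of $\Sigma$.
There $u$ lies in the cone, $\mu<D\le T<L'$, and $w\ge1$.

Call a quantity {\it negligible} if it is
$O\big(\sqrt\kappa\,(\E+w|u|^3)\big)$. On the cone
$|u|^3=O(D^3)=O(t_2s_1^2s_2)$ by \eqref{aniso}. So by lemma
\ref{coarse} the integral over $\Sigma$ of a negligible quantity is
$O(\sqrt\kappa)$. By lemma \ref{ell}, the inequality
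$2ab\le a^2+b^2$, and $|u|\ge\mu$, each of
\begin{equation}\label{negl}
w\kappa|A||H|,\quad w\kappa^2\frac{|H|^2}{|u|},\quad
w\kappa|u||H|,\quad w\kappa|u|^3,\quad w\kappa|u|
\end{equation}
is negligible.

On $\Sigma$ we have $\nabla\log w=O(\kappa^2|H|/|u|)$. Together with
\eqref{expand} and the choice of $\eta$, this gives
\begin{equation}\label{sig}
\sigma=w\big(U+O(\kappa)\big),\qquad
\nabla\sigma=w\Big(\nabla U-\frac\kappa2\nabla Z
+O\big(\kappa^2|H|/|u|\big)\Big).
\end{equation}
Note also that $\nabla U$ and $\nabla Z$ are $O(|H|/|u|)$, and that
$\Phi=O(|u|)$. By \eqref{K} and \eqref{sig}, $\mathcal K(\sigma,\beta)$
equals $w\Phi(R_h+W)$ up to a negligible term. Since $\int\E\le C$, it
remains to prove
\begin{equation}\label{goal}
\sum_{i,j}\ip{\nabla_j\sigma_i}{\nabla_i\beta_j}\ \ge\
-C\mu^{1/4}\E-\mbox{(negligible)}.
\end{equation}

The left side of \eqref{goal} is
\[ \Phi\sum_{i,j}\ip{\nabla_j\sigma_i}{\nabla_iU_j}
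+\sum_iY_i\nabla_i\Phi,\qquad
Y_i=\sum_j\ip{\nabla_j\sigma_i}{\nu_j}. \]
By \eqref{sig} the first term is $w\Phi Q+O(w\kappa|A||H|)$, and
$Q\ge0$ by lemma \ref{polar}.

For the second term we use $\dv\sigma=0$ to write
\[ Y_i=\sum_j\ip{\nabla_j\sigma_i}{\nu_j}
+\sum_j\ip{\nabla_j\sigma_j}{\nu_i}, \]
and substitute \eqref{sig}. The contributions of $\nabla U$ cancel,
because $A_{jij}+A_{jji}=0$. By formula \ref{der},
$\ip{\nabla_jZ_i}{\nu_j}=\ip{\nabla_jZ_j}{\nu_i}+O(|A|)$. So $\nabla Z$
contributes $-w\kappa\ip{\dv Z}{\nu_i}+O(w\kappa|A|)$, and
\begin{equation}\label{flux}
Y_i=2w\kappa\,\frac{\nabla_iD}{s_i}
+O\big(w\kappa|A|+w\kappa^2|H|/|u|\big).
\end{equation}
This is the reason for our choice of norm: to leading order, $Y$ is a
positive operator applied to $\nabla D$. On the other hand, from
$|T\zeta'(T)|\le\kappa$ and $|\nabla(\alpha\circ\psi)|\le C|u|$,
\[ \nabla\Phi=\alpha\zeta\,(\nabla D-\mu\nabla T)
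+O\big(\kappa|H|+|u|^2\big). \]
Multiplying by \eqref{flux}, all the error terms are bounded by members
of the list \eqref{negl}. Thus
\[ \sum_jY_j\nabla_j\Phi=2w\kappa\,\alpha\zeta\sum_jN_j
+\mbox{(negligible)},\qquad
N_j=\frac{\nabla_jD\,(\nabla_jD-\mu\nabla_jT)}{s_j}. \]
By the first part of lemma \ref{ell}, \eqref{goal} will follow from
\begin{equation}\label{Nj}
N_j\ge-4\mu^{1/4}D\,G_j .
\end{equation}

Suppose first that $j\ne1$. Completing the square and using
$\mu s_k\le D$,
\[ N_j\ge-\frac{\mu^2}{4s_j}\Big(\sum_ks_ky_{jk}\Big)^2
\ge-\frac34\,\mu D\sum_k\frac{s_k}{s_j}\,y_{jk}^2 . \]
The terms with $k\ne j$ occur in $G_j$, and
$y_{jj}^2\le4\Delta_j^2+2(s_1/s_j)y_{j1}^2$. Hence
$N_j\ge-3\mu DG_j$.

For $j=1$ we instead write
\[ N_1=\frac{D\bar y_1}{s_1}\Big((D-\mu T)\,\bar y_1
-\mu\sum_ks_k(y_{1k}-\bar y_1)\Big)
\ge-2\mu D\,|\bar y_1|\,\Delta_1 . \]
Since $|\bar y_1|\le|y_{12}|+\Delta_1$,
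\[ |\bar y_1|\,\Delta_1\le\Delta_1^2+\frac12\sqrt{\frac{s_1}{s_2}}
\Big(\frac{s_2}{s_1}\,y_{12}^2+\Delta_1^2\Big)
\le2\sqrt{\frac{s_1}{s_2}}\;G_1 . \]
On the cone $\mu^3s_1^3\le D^3\le s_1s_2^2$, so
$\sqrt{s_1/s_2}\le\mu^{-3/4}$. This proves \eqref{Nj}, and with it the
lemma. \qed

\begin{thm}[The Comparison Theorem]\label{main}
Let $(M,h)$ and $(N,g)$ be closed, connected, oriented Riemannian
3-manifolds, and suppose $g$ has nonpositive sectional curvature. Then
every continuous map $f:M\to N$ satisfies
\[ |\deg f|\int_N\sqrt{\det P}\;dv_g\ \le\
\int_M\left(R_h^-/6\right)^{3/2}dv_h . \]
\end{thm}
\pf We may assume $f$ is smooth. Let $\alpha$, $\mu$, $\kappa$ and
$\psi$ be as above, and put $r=R_h^-/6$. The map $\psi$ lies in
$W^{1,4}$ and is homotopic to $f$, so the degree formula gives
\begin{equation}\label{deg}
|\deg f|\int_N\alpha^3\,dv_g\le\int_M\alpha^3D^3\,dv_h .
\end{equation}

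By \eqref{amgm}, $W\ge6\alpha^2D^2\ge6\Phi^2$. Lemma \ref{sharp}
therefore gives
\[ \int_Mw\Phi^3\le\int_Mw\,r\,\Phi+C\mu^{1/4}+O(\sqrt\kappa). \]
By Young's inequality $r\Phi\le\frac13\Phi^3+\frac23r^{3/2}$. Also
$w\le1+O(\kappa^2|u|)$, since $x^a\le1+ax$ for $x\ge0$ and $0<a\le1$,
and $\int|u|\le C$. Hence
\begin{equation}\label{good}
\int_Mw\Phi^3\le\int_Mr^{3/2}+C\mu^{1/4}+O(\sqrt\kappa).
\end{equation}

We cover $M$ by four sets and estimate the right side of \eqref{deg} on
each.
\begin{enumerate}
\item Where $D\le\sqrt\mu$, the contribution is at most $C\mu^{3/2}$.
\item Where $\sqrt\mu<D\le\sqrt\mu\,T$, we have $w\ge1$ and
$s_3\le D\le3\sqrt\mu\,s_1$. By \eqref{aniso} and lemma \ref{coarse}
the contribution is at most $C(\sqrt\mu+\kappa)$.
\item Where $T\ge L$, we have $\mu w\ge1$. By \eqref{aniso} and lemma
\ref{coarse} the contribution is at most $C\mu$.
\item Everywhere else $\zeta(T)=1$, $\varphi\ge(1-2\sqrt\mu)D$ and
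$w\ge1$. The contribution is at most
$(1-2\sqrt\mu)^{-3}\int_Mw\Phi^3$.
\end{enumerate}
Combining these with \eqref{good},
\[ |\deg f|\int_N\alpha^3\,dv_g\le\int_Mr^{3/2}\,dv_h
+C\mu^{1/4}+O(\sqrt\kappa). \]
Let $\kappa\to0$ and then $\mu\to0$. Finally let $\alpha$ converge
uniformly to $(\det P)^{1/6}$. \qed

A hyperbolic metric has $P=I$, so its objective function is its volume.
This gives:

\begin{cor}[Schoen's Conjecture in Dimension Three]\label{schoen}
If $(N,g_0)$ is hyperbolic and $h$ is any metric on $N$, then
$\int_N(R_h^-/6)^{3/2}dv_h\ge\Vol(g_0)$. In particular $R_h\ge-6$
implies $\Vol(h)\ge\Vol(g_0)$.
\end{cor}

\begin{remark}
Corollary \ref{schoen} says that the hyperbolic metric realizes the
Yamabe invariant, as conjectured in \cite{Sc}. The statement is a known
consequence of Perelman's work \cite{Pe} (see \cite{AST}, where it is
the basis of lower bounds for volume). Only its proof is new.

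For targets of variable curvature, the closest earlier result is the
Schwarz lemma of Besson, Courtois and Gallot \cite{BCG}. In dimension
three it gives $|\deg f|\Vol(g)\le\Vol(h)$ when $\sec_g\le-1$ and
$\Ric_h\ge-2h$. Combined with Perelman's work it gives theorem
\ref{main} with $\sqrt{k_1k_2k_3}$ replaced by the constant
$(\min_N\min_ik_i)^{3/2}$. Theorem \ref{main} instead uses all three
curvatures at every point, and allows them to vanish on part of $N$.
Connell and Wang \cite{CW} showed by Bochner methods that one point of
negative curvature makes the simplicial volume of a nonpositively
curved manifold positive.
\end{remark}

\section{Metric Uniformization}\label{sec:5}

Leibon's discrete objective function is the total volume of hyperbolic
pieces built from angle data, and its critical points are the data for
which the pieces fit together. The function $V$ works the same way. If
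$g$ has negative sectional curvature, put
\[ B=\sqrt{\det P}\;P^{-1},\qquad\hat g=g(B\,\cdot\,,B\,\cdot\,). \]
Then $V(g)=\Vol(\hat g)$. When the Levi-Civita connection of $g$ is
carried over to $\hat g$ by $B$, it has exactly the curvature of
hyperbolic space. It may however have torsion, and the torsion vanishes
precisely when $B$ satisfies the Codazzi equation.

\begin{thm}[The Variational Principle]\label{unif}
For a metric $g$ of negative sectional curvature on $N$, the following
are equivalent.
\begin{enumerate}
\item[(a)] $g$ maximizes $V$ among all nonpositively curved metrics on
$N$.
\item[(b)] $g$ is a critical point of $V$.
\item[(c)] $B$ is a Codazzi tensor: $(\nabla_XB)Y=(\nabla_YB)X$.
\item[(d)] $\hat g$ is hyperbolic.
\end{enumerate}
\end{thm}
\pf Negative curvature is an open condition, so (a) implies (b). If (d)
holds, apply theorem \ref{main} to the identity map with $h=\hat g$. It
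gives $V(g')\le\Vol(\hat g)=V(g)$ for every nonpositively curved $g'$,
which is (a).

For the other two implications we use $\mathbb R^3$-valued forms, with
$\cdot$ and $\times$ denoting the dot and cross products combined with
the wedge product. The triple product of three 1-forms is symmetric.
Since $N$ is parallelizable, $g$ has a global orthonormal coframe
$\theta$. Let $d_\omega=d+\omega\times$ be the Levi-Civita connection,
so that $d_\omega\theta=0$ and $d_\omega^2=\Omega\times$ with
$\Omega=\frac12P(\theta\times\theta)$. The cofactor matrix of $B$ is
$P$. Hence the coframe $e=B\theta$ of $\hat g$ satisfies
\[ \Omega=\tfrac12\,e\times e,\qquad V=\tfrac16\int_Ne\cdot(e\times e). \]
Condition (c) says that $d_\omega e=0$. In that case $\omega$ is the
Levi-Civita connection of $e$, and the first identity says that
$\hat g$ is hyperbolic. So (c) implies (d).

It remains to show that (b) implies (c). The map
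$\lambda\mapsto\lambda\times\theta$ from 1-forms to 2-forms is
bijective, so we may write $d_\omega e=\lambda\times\theta$. Under an
arbitrary variation $\dot\theta$ of the coframe we have
$d_\omega\dot\theta+\dot\omega\times\theta=0$ and
$d_\omega\dot\omega=\dot\Omega=e\times\dot e$. Integrating by parts
twice,
\[ 2\dot V=\int e\cdot d_\omega\dot\omega
=\int\dot\omega\cdot(\lambda\times\theta)
=-\int\lambda\cdot d_\omega\dot\theta
=-\int d_\omega\lambda\cdot\dot\theta . \]
So $d_\omega\lambda=0$ at a critical point. Write $\lambda=\Lambda e$
for a matrix $\Lambda$. The equation
$\Omega\times\lambda=d_\omega^2\lambda=0$ says that $\Lambda$ is
symmetric. Since $B$ is symmetric, $\theta\cdot e=0$; differentiating
this gives $\theta\cdot(\lambda\times\theta)=0$, that is,
$\tr(\Lambda B)=0$. Therefore
\begin{align*}
0=\int e\cdot d_\omega\lambda=\int\lambda\cdot(\lambda\times\theta)
&=\int\left((\tr\Lambda B)^2-\tr(\Lambda B\Lambda B)\right)dv_g\\
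&=-\int\left|B^{1/2}\Lambda B^{1/2}\right|^2dv_g .
\end{align*}
So $\lambda=0$, which is (c). \qed

\begin{cor}\label{max}
Let $(N,g_0)$ be a closed hyperbolic 3-manifold. Then
\[ \max_{\sec_g\le0}\ \int_N\sqrt{\det P}\;dv_g\ =\ \Vol(g_0)\ =\
\min_h\ \int_N\left(R_h^-/6\right)^{3/2}dv_h , \]
and in particular \eqref{squeeze} holds. A negatively curved metric $g$
attains the maximum if and only if $\hat g$ is hyperbolic.
\end{cor}
\pf After passing to a double cover if necessary, $N$ is oriented. By
theorem \ref{main} every integral on the left is at most every integral
on the right, and both equal $\Vol(g_0)$ at $g_0$. For \eqref{squeeze}
note that $-R_g=2(k_1+k_2+k_3)$. The last statement is theorem
\ref{unif}. \qed

\begin{remark}
By geometrization every closed negatively curved 3-manifold is
hyperbolic, so corollary \ref{max} applies to all of them. None of our
proofs uses this.
\end{remark}

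\begin{remark}
The metric $\hat g$ is the cross curvature tensor of Chow and Hamilton
\cite{CH}. They showed that $V$ is nondecreasing along the flow
$\partial_tg=2\hat g$, and conjectured that after normalization this
flow carries every negatively curved metric to a hyperbolic one. The
conjecture is known near the hyperbolic metric \cite{KY}, and for
metrics induced on cocompact convex spacelike hypersurfaces of
Minkowski space \cite{ACFM}. The latter metrics satisfy (c), with $B$
the shape operator, so the maximizers of $V$ form an infinite
dimensional family. The relations between the Codazzi condition, such
embeddings, and the stationarity of $V$ are discussed in \cite{BIS}.
What theorem \ref{unif} adds is the global statement (a).

The discrete counterpart of $V$ is the volume of an angle structure, in
the program of Casson and Rivin \cite{FG}. Ge \cite{Ge} recently proved
that every cusped hyperbolic 3-manifold has an ideal triangulation on
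which that program succeeds.
\end{remark}

\section{Questions}\label{sec:6}

\begin{question}
Theorem \ref{main} bounds $V$ from above on any closed 3-manifold,
without assuming that a hyperbolic metric exists. Can one show directly
that the supremum over negatively curved metrics is attained? By
theorem \ref{unif} this would hyperbolize negatively curved 3-manifolds
without the Ricci flow.
\end{question}

\begin{question}
Lemma \ref{polar} holds in every dimension, by applying its proof to
each triple of indices. So does the pointwise inequality $W\le-R_h$ for
smooth minimizers of the trace norm, where $u$ is invertible. But the
coarse estimate is cubic in $u$, and controls the Jacobian only up to
dimension three. Can the Jacobians of the approximate minimizers
concentrate in higher dimensions? Ruling this out appears to be the
main step toward Schoen's conjecture there.
\end{question}

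\begin{question}
Leibon obtains his objective function on surfaces by averaging a
discrete one over random Delaunay triangulations. Is $V$ such an
average?
\end{question}

\end{document}
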